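# Representer theorems beyond Carathéodory's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse representer theorems say that a regularized problem with $n$ measurements has a solution with at most $n$ atoms. We show that for random data the exact solutions are far sparser, and we find the correct order in two central cases.

For every dual Banach norm and additive Gaussian noise, the number of atoms is bounded by the Gaussian complexity of the measurements. For ReLU networks with weight decay this gives $O(\sqrt n)$ neurons in every dimension, and $n^{d/(2d+3)}$ up to logarithms in dimension $d$. That exponent is sharp. For Unser's sparse kernel expansions it also gives uniqueness.

A second method treats randomness in the sampling points. It shows that the unconstrained nonparametric maximum likelihood estimator of a subgaussian Gaussian location mixture in $\mathbb R^d$ has $O((\log n)^d)$ atoms, and that this order is attained. For $d\ge2$ the best previous bound was $n$.

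## 1. Introduction

Let $\mathcal X$ be a Banach space, let $\nu_1,\dots,\nu_n\in\mathcal X$, and write $\nu f=(\langle\nu_i,f\rangle)_{i\le n}$. Following Unser [1], consider

$$\min_{f\in\mathcal X'}\ \rho(y-\nu f)+\psi(\|f\|).\tag{1}$$

An *atom* is an extreme point of the unit ball of $\mathcal X'$. The sparse representer theorem [1, 2, 3] says that every extreme point of the solution set is a combination of at most $n$ atoms. But a classical Hilbert-space kernel expansion also has $n$ terms. So the theorem leaves open why these regularizers produce sparse solutions, and how sparse they are. It also leaves open uniqueness, a question raised in the conclusion of [1].

### 1.1 Previous results

**General regularizers and networks.** Bounds of Carathéodory type are optimal in the worst case [4]. For ReLU networks the representer theorems give about $n$ neurons [5, 6]. Dual certificates give exact counts for sparse signals under nondegeneracy and small noise [7]; see [8] for that approach to networks.

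For least squares, face dimensions and support sizes are related to degrees of freedom [9, 10, 11]. For that loss, a version of Theorem 1(a) in expectation is a short step from those ideas and Stein's formula.

**Mixtures.** Let $\varphi$ be the standard Gaussian density on $\mathbb R^d$. A nonparametric maximum likelihood estimator (NPMLE) maximizes $\sum_i\log(\varphi*G)(X_i)$ over probability measures $G$. Equivalently, it solves the total-variation kernel problem
$$\min_{\mu\ge0}\ -\sum_i\log(\varphi*\mu)(X_i)+n\|\mu\|.$$

- Lindsay [12] proved the bound of $n$ atoms. Wang [13] proved almost sure uniqueness in all dimensions.
- For $d=1$ and subgaussian mixing distributions, Polyanskiy and Wu [14] proved the sharp bound $O(\log n)$. Their deterministic bound in terms of the range of the data has no analogue for $d\ge2$ [15].
- Han, Shen and Wu [16] proved $O((\log n/\log\log n)^d)$ when the estimator and the true means are confined to a fixed cube.
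- Jiang [17] proved a similar bound for a randomly reweighted likelihood on a fixed compact set.

For the ordinary unconstrained estimator with $d\ge2$, I know of no earlier bound better than $n$.

### 1.2 New results

In (1), assume that $\rho:\mathbb R^n\to\mathbb R$ is $C^2$ and bounded below, with positive definite Hessian. Assume that $\psi:[0,\infty)\to[0,\infty)$ is convex and strictly increasing. The solution set is then nonempty, convex and weak\*-compact. All solutions share one fitted vector $z(y)=\nu f$ and have norm $\|z(y)\|_*$, where $\|z\|_*=\min\{\|f\|:\nu f=z\}$. Define
$$V(y)=\{v:\ \|z(y)\pm\epsilon v\|_*\le\|z(y)\|_*\text{ for some }\epsilon>0\},\qquad K(y)=1+\dim V(y).$$
Every extreme solution is a combination of at most $K(y)$ atoms (Lemma 5).

Let $y=y_0+\sigma g$, where $y_0\in\mathbb R^n$ is arbitrary and $g\sim N(0,I_n)$. A statement **holds at level $(B,\delta)$** if the probability that it fails while the solutions have norm at most $B$ is at most $\delta\in(0,1)$. Put $T=\{\nu f:\|f\|\le B\}$.

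**Theorem 1 (all dual Banach norms).** Each of the following holds at level $(B,\delta)$, with an absolute constant $C$.

(a) $\displaystyle K\le C\Big(\frac B\sigma\,\mathbb E\Big\|\sum_i g_i\nu_i\Big\|_{\mathcal X}+\log\frac2\delta\Big).$

(b) Fix a subspace $U\subset\mathbb R^n$ of dimension $D$. Put $w=\mathbb E\sup_{z\in T}\langle g,P_{U^\perp}z\rangle$ and $r=\max_{z\in T}|z|$. Then
$$K\le C\Big(D\log\Big(2+\frac r\sigma\Big)+\frac w\sigma+\log\frac2\delta\Big).$$

(c) Fix $t,\varepsilon>0$. Let $N(\varepsilon)$ be the least size of an $\varepsilon$-net in $T$, and put $w(\varepsilon)=\mathbb E\sup\{\langle g,z-z'\rangle:z,z'\in T,\ |z-z'|\le\varepsilon\}$. Then
$$(K-1)\log(1+t)\le2\log\frac{2N(\varepsilon)}\delta+\frac{t\,w(\varepsilon)}\sigma+\frac{t^2\varepsilon^2}{\sigma^2}.$$

No sparsity of the signal, incoherence or nondegeneracy is assumed.

For ReLU networks take $\mathcal X=C(S^d)$ and $\nu_i(\theta)=(\theta\cdot\tilde x_i)_+$, where $\tilde x_i=(x_i,1)$ and $x_i$ lies in the unit ball of $\mathbb R^d$. Atoms are signed neurons. With $\psi(t)=\lambda t$, problem (1) is the standard convex form of training a two-layer network of unlimited width with weight decay on all parameters.

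**Theorem 2 (ReLU networks).** Put $\Gamma=2+B\sqrt n/\sigma$.

(a) For every design, $K\le C(\Gamma+\log(2/\delta))$ at level $(B,\delta)$, with $C$ independent of $d$.

(b) For every design, $K\le C_d(\Gamma^{2d/(2d+3)}\log\Gamma+\log(2/\delta))$ at level $(B,\delta)$.

(c) The exponent is sharp. Let $d\ge2$ and $\kappa=n^{d/(2d+3)}$. Let the $x_i$ be i.i.d. uniform on the ball, and let $y=\nu\mu^*+g$ with $\|\mu^*\|\le1$. Take $\rho=\frac12|\cdot|^2$ and $\psi(t)=\lambda t$ with $\lambda=\kappa\log n$. Uniformly in $\mu^*$, we have $K\le C_d\kappa\log n$ with probability $1-o(1)$. For suitable $\mu^*=\mu_n^*$, with probability $1-o(1)$, every solution has at least $c_d\kappa/\log^2n$ neurons.

For the sparse kernel expansions of [1, §4.2], take $\mathcal X=C_0(\mathbb R^d)$ and $\nu_i(\tau)=\exp(-|x_i-\tau|^\alpha)$ with $|x_i|\le1$.

**Theorem 3 (kernel expansions).** Let $d\ge2$ and $0<\alpha\le2$. The constants below depend only on $d,\alpha,A$.

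(a) $K\le C(B\sqrt n/\sigma+\log(2/\delta))$ at level $(B,\delta)$.

(b) For almost every design, if $B/\sigma\le c\sqrt n$ and $n$ is large, the solution is unique at level $(B,2e^{-cn})$.

(c) If $\alpha=2$, $B/\sigma\le n^A$ and $n$ is large, then $K\le C(\log n/\log\log n)^d$ at level $(B,n^{-A})$.

The NPMLE has no labels to perturb. Its randomness lies in the measurement functionals themselves, and this requires a different method.

**Theorem 4 (NPMLE).** Fix $d\ge1$ and $A\ge1$. Let $X_i=\xi_i+Z_i$, where the $\xi_i$ are deterministic with $|\xi_i|\le A\sqrt{\log n}$ and the $Z_i$ are i.i.d. $N(0,I_d)$. There are $C$ and $n_0$, depending only on $d$ and $A$, such that (a) and (b) hold for $n\ge n_0$.

(a) With probability at least $1-n^{-A}$, the union of the supports of all unconstrained NPMLEs has at most $C(\log n)^d$ points.

(b) For the NPMLE constrained to any given nonempty compact set $\Theta\subset\{|\theta|\le A\}$, the same holds with $C(\log n/\log\log n)^d$.

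(c) If instead the $\xi_i$ are i.i.d. $N(0,I_d)$, then with probability $1-o(1)$ every unconstrained NPMLE has at least $c_d(\log n)^d$ support points.

By conditioning on the means, (a) applies to i.i.d. samples with any subgaussian mixing distribution. So (a) and (c) give the Polyanskiy–Wu theorem in every dimension, with the sharp order. Part (b) extends the bound of [16] for general mixtures to arbitrary compact sets, without requiring the true means to lie in the set.

**Methods.** Theorem 1 rests on a change of variables in the spirit of Steiner formulas [18]. It is the additive-noise counterpart of the one Jiang [17] uses for random likelihood weights. Jiang also deduces uniqueness from sparsity, as we do in Theorem 3(b).

Theorem 4 rests on a new argument. The maximal log-likelihood is a convex function of the sample, up to a fixed quadratic term. Its curvature forces *every* feasible combination of active kernels, however much cancellation it contains, to be close to a fixed low-dimensional space in relative error.

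We use standard facts about Lipschitz and convex functions [19] and Gaussian processes [20].

## 2. Proof of Theorem 1

**Lemma 5.** Every extreme solution of (1) is a nonnegative combination of at most $K(y)$ atoms.

*Proof.* This is the Dubins–Klee argument used in [2]. Let $f\ne0$ be an extreme solution, let $\mathcal A$ be the closed ball of radius $\|f\|$, and put
$$W=\{h:f\pm\epsilon h\in\mathcal A\text{ for some }\epsilon>0\}.$$
Then $\nu W\subset V(y)$. If $h\in W$ and $\nu h=0$, then $f\pm\epsilon h$ are solutions, so $h=0$. Hence $\dim W\le K-1$.

The compact set $\mathcal A\cap(f+W)$ is the smallest face of $\mathcal A$ containing $f$. By the theorems of Minkowski and Carathéodory, $f$ is a convex combination of at most $K$ of its extreme points. These are extreme in $\mathcal A$. ∎

Non-extreme solutions can be pruned. Suppose $f=\sum_jc_je_j$ is a finite combination of atoms that solves (1), with $c_j>0$ and $\sum c_j=\|f\|$. Then all $\nu(e_j-e_1)$ lie in $V(y)$. By Carathéodory's theorem, some solution uses at most $K$ of these same atoms.

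**Lemma 6.** For every probability density $p$ on $\mathbb R^n$, every $a\in\mathbb R^n$ and every $t>0$,
$$\int(1+t)^{K(y)-1}\,p\big(y+t(z(y)-a)\big)\,dy\le1.$$

*Proof.* Let $\mathcal R(z)=\psi(\|z\|_*)$, with value $+\infty$ off the range of $\nu$. Write $e=y-z(y)$. The fit is characterized by $\nabla\rho(e)\in\partial\mathcal R(z)$. For two data vectors, monotonicity of $\partial\mathcal R$ gives
$$\langle\nabla\rho(e)-\nabla\rho(e'),\,z-z'\rangle\ge0.\tag{2}$$

By coercivity $z$ is locally bounded. So, locally, (2) implies
$$c|e-e'|^2\le\langle\nabla\rho(e)-\nabla\rho(e'),y-y'\rangle\le C|e-e'|\,|y-y'|.$$
Thus $z$ is locally Lipschitz. The function $K$ is Borel, because each set $\{\dim V\ge j\}$ is a countable union of closed sets.

At a point of differentiability let $J=Dz$ and $H=\nabla^2\rho(e)$. By (2), $\langle H(v-Jv),Jv\rangle\ge0$, and so $\langle Hv,Jv\rangle\ge0$ for all $v$. Since $H$ is positive definite, every eigenvalue of $J$ has nonnegative real part.

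If $v\in V(y)$, then $\mathcal R$ is constant on a segment through $z$ in direction $v$. The subgradient $\nabla\rho(e)$ is therefore orthogonal to $v$, and is a subgradient all along that segment. Hence $z(y+sv)=z(y)+sv$ for small $s$, and $Jv=v$. It follows that
$$|\det(I+tJ)|\ge(1+t)^{K-1}.$$

Finally, $y\mapsto y+t(z(y)-a)$ is injective. Equal images give $e-e'=-(1+t)(z-z')$. Then (2) and strict convexity of $\rho$ force $e=e'$, and hence $z=z'$. The area formula now proves the lemma. ∎

*Proof of Theorem 1(c).* Put $u=\log(2N(\varepsilon)/\delta)$ and fix a point $a$ of a minimal net. Apply Lemma 6 to the density of $y$, and use Markov's inequality. With probability at least $1-e^{-u}$,
$$(K-1)\log(1+t)\le u+\frac t\sigma\langle g,z(y)-a\rangle+\frac{t^2}{2\sigma^2}|z(y)-a|^2.$$
By Gaussian concentration, with probability at least $1-e^{-u}$,
$$\sup\{\langle g,z-a\rangle:z\in T,\ |z-a|\le\varepsilon\}\le w(\varepsilon)+\varepsilon\sqrt{2u}.$$
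Take a union bound over the net. If $z(y)\in T$, choose $a$ within $\varepsilon$ of $z(y)$, and use $t\varepsilon\sqrt{2u}/\sigma\le u+t^2\varepsilon^2/(2\sigma^2)$.

*Proof of (b) and (a).* Take $t=1$ and $\varepsilon^2=\sigma^2+\sigma w$. Cover $P_UT$ by the volume bound and $P_{U^\perp}T$ by Sudakov's inequality. This gives
$$\log N(\varepsilon)\le D\log(1+8r/\varepsilon)+Cw^2/\varepsilon^2.$$
Also $w(\varepsilon)\le\varepsilon\sqrt D+2w$. Substituting in (c) gives (b). Part (a) is the case $U=\{0\}$. ∎

## 3. Proof of Theorem 2

**(a)** The Sudakov–Fernique inequality gives $\mathbb E\|\sum g_i\nu_i\|_\infty\le2\,\mathbb E|\sum g_i\tilde x_i|\le2\sqrt{2n}$. Apply Theorem 1(a).

**(b)** We linearize neurons on cells of parameter space, a familiar device in zonoid and network approximation (cf. [22]). Constants may now depend on $d$.

The half-spaces $\{x\in\mathbb R^{d+1}:\theta\cdot x>0\}$ cut $O(m^d)$ subsets from any $m$ points. Haussler's packing lemma [21, Lemma 5.14] therefore gives, for any probability measure and $0<\beta<1$, a $\beta$-net of size at most $C\beta^{-d}$ in the symmetric-difference metric.

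Apply it to the average of the empirical measure of the $\tilde x_i$ and the uniform measure on $S^d$. Every $\theta$ then has a net point $\theta_j$ with $|\theta-\theta_j|\le2\pi\beta$, whose half-space disagrees with that of $\theta$ on at most $2\beta n$ data points.

Let $U$ be spanned by the vectors $\big((v\cdot\tilde x_i)\mathbf 1\{\theta_j\cdot\tilde x_i>0\}\big)_i$, over all $v$ and $j$. At a point of disagreement, $|\theta\cdot\tilde x_i|\le C\beta$. So every vector $(\nu_i(\theta))_i$ lies within $C\sqrt n\beta^{3/2}$ of $U$. These vectors form a $\sqrt{2n}$-Lipschitz image of $S^d$, so Dudley's bound yields
$$D\le C\beta^{-d},\qquad w\le CB\sqrt n\,\beta^{3/2}\sqrt{\log(2/\beta)}.\tag{3}$$
Take $\beta=\Gamma^{-2/(2d+3)}$ in Theorem 1(b).

**(c), upper bound.** Let $\mathcal H=\{\mu:\|\mu\|\le4,\ |\nu\mu|^2\le5\lambda\}$ and $Y=\sup_{\mu\in\mathcal H}\langle g,\nu\mu\rangle$. By (3),
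$$\mathbb EY\le C\sqrt{\lambda\kappa}+C\kappa\sqrt{\log n}=o(\lambda).$$
By concentration, $Y\le\lambda$ with probability $1-o(1)$.

On this event we use the usual convexity localization. Let $\hat\mu$ be a solution and put $\mu_s=\mu^*+s(\hat\mu-\mu^*)$ for $0\le s\le1$. The objective at $\mu_s$ is at most its value at $\mu^*$, so
$$\tfrac12|\nu(\mu_s-\mu^*)|^2+\lambda\|\mu_s\|\le\langle g,\nu(\mu_s-\mu^*)\rangle+\lambda.$$
While $\mu_s-\mu^*\in\mathcal H$, the right side is at most $2\lambda$. This makes both inequalities defining $\mathcal H$ strict, so the segment never leaves $\mathcal H$. Therefore
$$\|\hat\mu\|\le2,\qquad|\nu(\hat\mu-\mu^*)|\le2\sqrt\lambda.\tag{4}$$
Part (b), with $B=2$ and $\delta=1/n$, gives the upper bound.

**(c), lower bound.** By Siegel and Xu [22], the networks with $\|\mu\|\le1$ have metric entropy at least $c\varepsilon^{-2d/(d+3)}$ in $L^2$ of the unit ball, for small $\varepsilon$. Take $\varepsilon^2=100\lambda/n$. For large $n$ there is then an $\varepsilon$-separated family $\mathcal G$ of $\lceil e^{\kappa/\log n}\rceil$ such networks.

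They are bounded by $\sqrt2$. By Chernoff's inequality and a union bound, with probability $1-o(1)$ all distinct members satisfy $|\nu\mu-\nu\mu'|^2\ge50\lambda$.

For $k\le n$, the fitted vectors of networks with at most $k$ neurons and norm at most $2$ have a $\sqrt\lambda$-net of size $n^{Ck}$. Each net point is within $3\sqrt\lambda$ of the fitted vector of at most one member of $\mathcal G$. Take $k=\lfloor c\kappa/\log^2n\rfloor$ with $c$ small. Then only an $o(1)$ fraction of the $\mu^*\in\mathcal G$ admit a $k$-neuron network satisfying (4). Averaging over $\mathcal G$ gives the required $\mu_n^*$. ∎

## 4. Proof of Theorem 3

Write $h(x)=e^{-|x|^\alpha}$.

**(a)** By Hölder continuity and decay, the translates of $h$ have sup-norm covering numbers at most $C\varepsilon^{-C}$ on the unit ball. Dudley's bound gives $\mathbb E\|\sum g_i\nu_i\|_\infty\le C\sqrt n$. Apply Theorem 1(a).

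**(b)** Consider $\sum_{j\le s}c_jh(\cdot-\tau_j)$ with distinct $\tau_j$ and nonzero $c_j$. It is not identically zero, because $\hat h\ne0$ near the origin. It is real analytic on the connected set $\mathbb R^d\setminus\{\tau_j\}_j$. So its zero set has empty interior.

The set of $(c,\tau,x_1,\dots,x_n)$ for which this sum vanishes at every $x_i$ is definable in the o-minimal structure $\mathbb R_{\exp}$. By the fibre dimension formula [23], its dimension is at most $s(d+1)+n(d-1)$. If $s(d+1)<n$, this is less than $nd$, so its projection to the space of designs is null.

Hence, for almost every design, $\nu$ annihilates no nonzero measure with fewer than $n/(d+1)$ atoms. By (a), with $c$ small, $2K<n/(d+1)$ at the stated level. Any two extreme solutions therefore coincide, and the Krein–Milman theorem gives uniqueness.

**(c)** For $|x|\le1$, the entire function $\zeta\mapsto h(\zeta x-\tau)$ is bounded by $e^{|\zeta|^2}$. By Cauchy's estimate, its Taylor polynomial of degree $m$ has error at most $C(C/m)^{m/2}$ at $\zeta=1$.

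So $T$ lies within $\sigma/(4n^2)$ of a subspace of dimension $D\le C(\log n/\log\log n)^d$, and $\log N(\sigma/n^2)\le CD\log n$. Apply Theorem 1(c) with $t=n$ and $\varepsilon=\sigma/n^2$, using $w(\varepsilon)\le\varepsilon\sqrt n$. ∎

## 5. Proof of Theorem 4

In this section $C$ denotes constants depending only on $d$ and $A$. We use a large constant $P\ge4$, chosen after all of them, and we take $n$ large depending on $P$.

### 5.1 Setup

Choose $R=C_0\sqrt{\log n}$, with $C_0\ge1$, so that $\max_i|X_i|\le R-1$ with probability at least $1-n^{-A}/4$. Let $\mathbb B=\{|x|\le R\}$. From now on $\|\cdot\|$ and $\|\cdot\|_{C^2}$ denote the supremum and $C^2$ norms on $\mathbb B$. Let $\Pi_m$ be the space of polynomials of degree at most $m$.

When the data lie in $\mathbb B$, projecting an outside centre onto $\mathbb B$ brings it strictly closer to every data point. So in case (a) we may take $\Theta=\mathbb B$. Put $b=R$ in case (a) and $b=A$ in case (b).

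Let $\mathcal F$ be the convex set of functions
$$F(x)=\int_\Theta e^{\theta\cdot x-|\theta|^2/2}\,dG(\theta),$$
where $G$ is a probability measure. For $\mathbf x=(x_1,\dots,x_n)\in\mathbb R^{nd}$ put
$$\Psi_F(\mathbf x)=\sum_i\log F(x_i),\qquad\Phi(\mathbf x)=\max_{F\in\mathcal F}\Psi_F(\mathbf x).$$
Since $\varphi*G=\varphi F$, the maximizers correspond to the NPMLEs. Each $\log F$ is convex, so $\Phi$ is convex. Every $F\in\mathcal F$ satisfies
$$F\ge n^{-C}\text{ on }\mathbb B,\qquad\|F\|_{C^2}\le n^C.\tag{5}$$

Put $L_m=ne^m$. For $m\ge CbR$, the Taylor polynomial of $F$ of degree $m$ has $C^2$ error at most $C\sum_{j>m}j^2(bR)^j/j!\le(CbR/m)^m$. Consequently
$$\operatorname{dist}_{C^2}(F,\Pi_m)\le L_m^{-P}\qquad(F\in\mathcal F,\ m\ge m_0).\tag{6}$$
Here $m_0=\lceil C_P\log n\rceil$ in case (a) and $m_0=\lceil C_P\log n/\log\log n\rceil$ in case (b), where $C_P$ may depend on $P$. We will bound the number of support points by $d\binom{2m_0+d}{d}+2$.

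### 5.2 The sample controls polynomials

By pigeonhole, some unit ball with centre $x_*$, where $|x_*|\le A\sqrt{\log n}$, contains at least $n^{9/10}$ of the $\xi_i$. Let $\mathbb B_0$ be the ball of radius $\frac12\sqrt{\log n}$ about $x_*$, and put $\gamma=1/(5d)$.

Call $\mathbf x$ *regular* if all $|x_i|\le R-1$ and every point of $\mathbb B_0$ is within $n^{-\gamma}$ of some $x_i$.

Each of the $n^{9/10}$ selected observations has density at least $n^{-1/5}$ within distance $1$ of $\mathbb B_0$. So a given ball of radius $n^{-\gamma}/2$ centred in $\mathbb B_0$ is empty with probability at most $e^{-c\sqrt n}$. A union bound over a net shows that the sample is regular with probability at least $1-n^{-A}/2$.

**Lemma 7.** Suppose $\mathbf x$ is within $n^{-2}$ of a regular configuration in every coordinate. Then
$$\|q\|_{C^2}\le e^{Cm}\max_i|q(x_i)|\qquad\big(q\in\Pi_m,\ 1\le m\le2(\log n)^{d+1}\big).$$

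*Proof.* Enlarge the radius of $\mathbb B_0$ by $2n^{-\gamma}$ to obtain a ball $\mathbb B_1$. The sample points in $\mathbb B_1$ form a $4n^{-\gamma}$-net of it. Markov's polynomial inequality says that $\sup|\nabla q|\le m^2\sup|q|$ on any ball of radius at least $1$. Hence $\sup_{\mathbb B_1}|q|\le2\max_i|q(x_i)|$.

The ball $\mathbb B$ lies in a $C$-fold dilate of $\mathbb B_1$. Chebyshev's growth bound on lines through $x_*$ gives $\|q\|\le C^m\sup_{\mathbb B_1}|q|$. Markov's inequality on $\mathbb B$ then bounds the derivatives. ∎

### 5.3 Two curvature estimates

By Alexandrov's theorem, a convex function has a second-order Taylor expansion almost everywhere. Hessians of convex functions are meant in this sense.

Call $h$ *feasible at $F$* if $F\pm th\in\mathcal F$ for small $t$. Given $\mathbf x$ and $F$, write
$$Sh=\big(\nabla(h/F)(x_i)\big)_{i\le n}\in\mathbb R^{nd}.$$

**Lemma 8.** Suppose $\Phi$ has a second-order expansion at $\mathbf x$, $F$ is optimal at $\mathbf x$, and $h$ is feasible at $F$. Then for all $v\in\mathbb R^{nd}$,
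$$\langle Sh,v\rangle^2\le\Big(\sum_i\frac{h(x_i)^2}{F(x_i)^2}\Big)\ v^{\mathsf T}\nabla^2(\Phi-\Psi_F)(\mathbf x)\,v.$$

*Proof.* Put $u=h/F$. Optimality gives $\sum_iu(x_i)=0$. For fixed $a\in\mathbb R$ and small $t$, use $F+tah$ as a competitor at $\mathbf x+tv$:
$$(\Phi-\Psi_F)(\mathbf x+tv)\ge\sum_i\log\big(1+ta\,u(x_i+tv_i)\big)=t^2\Big(a\langle Sh,v\rangle-\frac{a^2}2\sum_iu(x_i)^2\Big)+o(t^2).$$
The nonnegative function $\Phi-\Psi_F$ vanishes at $\mathbf x$, and so does its gradient. Comparing second-order terms gives a quadratic in $a$ that is nonnegative for all $a$. Its discriminant gives the claim. ∎

The next estimate holds in all directions at once. This matters because our directions will depend on the point.

**Lemma 9.** Let $u$ be convex and Lipschitz on an open cube $Q\subset\mathbb R^N$ of side $s$. Outside a subset of relative measure at most $\delta$, the Hessian exists and satisfies
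$$v^{\mathsf T}\nabla^2u(x)\,v\le\frac{N^{3/2}}{\delta s}\operatorname{osc}_Q(v\cdot\nabla u)\quad\text{for every unit vector }v.$$
Here $\operatorname{osc}$ denotes essential oscillation.

*Proof.* Let $\bar H$ be the average of $\nabla^2u$ over $Q$. If $u$ is smooth, write $v^{\mathsf T}\nabla^2u\,v=\sum_jv_j\partial_j(v\cdot\nabla u)$ and integrate the $j$th term along the $j$th coordinate. This gives
$$v^{\mathsf T}\bar Hv\le\frac{\sqrt N}s\operatorname{osc}_Q(v\cdot\nabla u).$$
For general $u$, mollify on slightly smaller cubes. The mollified Hessians are positive semidefinite and converge almost everywhere to $\nabla^2u$. So Fatou's lemma gives the same inequality.

Almost everywhere, $\nabla^2u$ vanishes on $\ker\bar H$. Let $\bar H^+$ be the pseudoinverse. The nonnegative function $\operatorname{tr}(\bar H^+\nabla^2u)$ has average at most $N$, so it is at most $N/\delta$ outside a set of relative measure $\delta$. At such points $\nabla^2u\preceq(N/\delta)\bar H$. ∎

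### 5.4 The key estimate

Given $\mathbf x$ and $F$, define the subspace
$$U_m=\big\{\big(q(x_i)/F(x_i)^2\big)_{i\le n}:q\in(\Pi_{2m})^d\big\}\subset\mathbb R^{nd}.$$

**Proposition 10.** With probability at least $1-n^{-A}$, the sample is regular and has the following property. For every optimal $F$, every $h$ feasible at $F$, and every integer $m$ with $m_0\le m\le(\log n)^{d+1}$,
$$\operatorname{dist}(Sh,U_m)\le L_m^{\,C-P/4}\,\|h\|.$$

*Proof.* Fix $m$ and put $s=L_m^{-P/2}\le n^{-2}$. Write $a\lesssim a'$ for $a\le L_m^Ca'$. Tile $\mathbb R^{nd}$ by cubes of side $s$, and let $Q$ be a cube containing a regular configuration. Lemma 7 applies at every point of $Q$. Let $\mathcal F_Q$ be the set of functions that are optimal at some point of $Q$.

*Step 1: the optimizers in a cube are close.* Let $F,F'$ be optimal at $\mathbf x,\mathbf x'\in Q$ respectively, and put $\Delta=\|F-F'\|_{C^2}$.

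Optimality of $F$ gives $\sum_i(F'-F)(x_i)/F(x_i)\le0$. By (5) and strong concavity of the logarithm on bounded intervals,
$$\max_i|(F-F')(x_i)|^2\lesssim(\Psi_F-\Psi_{F'})(\mathbf x).$$
The function $\Psi_F-\Psi_{F'}$ is nonpositive at $\mathbf x'$ and has gradient $\lesssim\Delta$ on $Q$. So the right side is $\lesssim s\Delta$.

By (6), $F-F'$ is within $2s^2$ of $\Pi_m$ in $C^2$. Lemma 7 now gives $\Delta\lesssim\sqrt{s\Delta}+s^2$. Hence
$$\|F-F'\|_{C^2}\lesssim s\qquad(F,F'\in\mathcal F_Q).\tag{7}$$

*Step 2: the gradient barely moves in directions orthogonal to $U_m$.* Fix $\mathbf x\in Q$, an optimal $F$ at $\mathbf x$, and a unit vector $v\perp U_m$. Let $\mathbf x'\in Q$ be a point of differentiability of $\Phi$, with optimizer $F'$. Then $\nabla\Phi(\mathbf x')=\nabla\Psi_{F'}(\mathbf x')$.

Put $W=F\nabla F'-F'\nabla F$. The $i$th block of $\nabla(\Phi-\Psi_F)(\mathbf x')$ equals
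$$\frac{W(x_i')}{F(x_i')F'(x_i')}.$$
By (7), $\|W\|_{C^1}\lesssim s$. Using (5) and (7) again, this block differs from $W(x_i)/F(x_i)^2$ by $\lesssim s^2$. By (6), $W$ is uniformly within $\lesssim s^2$ of $(\Pi_{2m})^d$. Since $v\perp U_m$, we obtain
$$|v\cdot\nabla(\Phi-\Psi_F)|\lesssim s^2\quad\text{almost everywhere on }Q.\tag{8}$$

*Step 3: from small oscillation to small curvature.* Fix one $F_0\in\mathcal F_Q$. By (7), there is $\epsilon\lesssim s$ that bounds the operator norm of $\nabla^2(\Psi_{F'}-\Psi_{F_0})$ on $Q$ for all $F'\in\mathcal F_Q$. On $Q$, the function
$$u=\Phi-\Psi_{F_0}+\tfrac\epsilon2|\cdot|^2=\sup_{F'\in\mathcal F_Q}\big(\Psi_{F'}-\Psi_{F_0}+\tfrac\epsilon2|\cdot|^2\big)$$
is therefore convex. Apply Lemma 9 to $u$ with $\delta=n^{-A-1}$. The exceptional set does not depend on $F$, $v$ or $h$.

Let $\mathbf x$ be nonexceptional, and let $F$ and $v$ be as in Step 2. The function $u-(\Phi-\Psi_F)$ has Hessian between $0$ and $2\epsilon I$, so its gradient oscillates by $\lesssim s^2$ on $Q$. With (8), this gives $\operatorname{osc}_Q(v\cdot\nabla u)\lesssim s^2$. Hence
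$$v^{\mathsf T}\nabla^2(\Phi-\Psi_F)(\mathbf x)\,v\le v^{\mathsf T}\nabla^2u(\mathbf x)\,v\lesssim s.$$
Lemma 8 now gives $|\langle Sh,v\rangle|\lesssim\sqrt s\,\|h\|$ for every unit $v\perp U_m$. This is the claimed estimate.

*Step 4: probability.* On $Q$, the logarithm of the sample density oscillates by at most $2nR\sqrt d\,s\le\log2$. So the exceptional sets of all these cubes together have probability at most $2\delta$. Sum over the at most $(\log n)^{d+1}$ values of $m$, and add the probability of an irregular sample. ∎

### 5.5 Exponential sums

We need one polynomial approximation of $h$, at high degree, that is unaffected by cancellation among its terms.

**Lemma 11.** Let $h(x)=\sum_{j\le k}c_je^{\theta_j\cdot x}$ with $|\theta_j|\le R$, and put $\tau=5R^2+k$. For $r\ge1$, the homogeneous part $h_r$ of degree $r$ in the Taylor series of $h$ satisfies
$$\|h_r\|\le9^k(e\tau/r)^r\,\|h\|.$$

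*Proof.* Fix $x\in\mathbb B$ and $\zeta\in\mathbb C$. The nodes $w_j=e^{\theta_j\cdot x/\tau}$ satisfy $|w_j-1|\le\frac14$. Let $\sum_{l<k}a_lw^l$ interpolate the principal branch of $w^{\tau\zeta}$ at these nodes, counted with multiplicity.

By Cauchy's formula on $|w-1|=\frac12$, the divided difference of order $l$ is at most $2\cdot4^le^{\tau|\zeta|}$ in modulus. The coefficients of the $l$th Newton polynomial have absolute sum at most $(9/4)^l$. So $\sum_l|a_l|\le9^ke^{\tau|\zeta|}$.

Now $h(\zeta x)=\sum_{l<k}a_l\,h(lx/\tau)$, and each point $lx/\tau$ lies in $\mathbb B$. Thus $|h(\zeta x)|\le9^ke^{\tau|\zeta|}\|h\|$. Apply Cauchy's estimate on $|\zeta|=r/\tau$. ∎

### 5.6 Proof of (a) and (b)

Work on the event of Proposition 10, and write $x_i=X_i$. Suppose the supports of the NPMLEs together contain $k=d\binom{2m_0+d}{d}+3$ distinct points $\theta_1,\dots,\theta_k$.

**Some NPMLE has an atom at every $\theta_j$.** Put $a(\theta)=(e^{\theta\cdot x_i-|\theta|^2/2})_i$. For an NPMLE $G$, the barycentre $\int a\,dG$ lies in the relative interior of $\operatorname{conv}a(\operatorname{supp}G)$. So for each $\theta\in\operatorname{supp}G$, some measure with an atom at $\theta$ has the same barycentre and is therefore optimal. Average these measures over $j$, and let $F$ be the resulting optimizer.

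**Choice of $h$.** Every function
$$h(x)=\sum_jc_je^{\theta_j\cdot x-|\theta_j|^2/2}\qquad\text{with }\sum_jc_j=0$$
is feasible at $F$. These functions form a space of dimension $k-1\ge\dim U_{m_0}+2$. So we can choose $h\ne0$ with
$$h(0)=0,\qquad Sh\perp U_{m_0}.$$
Normalize $\|h\|=1$, and put $W=F\nabla h-h\nabla F=F^2\nabla(h/F)$.

**Approximation at dyadic degrees.** Let $M$ be the largest number $2^jm_0$ not exceeding $(\log n)^{d+1}$. For $m=m_0,2m_0,\dots,M$, Proposition 10 and (5) give $q_m\in(\Pi_{2m})^d$ with
$$\max_i|W(x_i)-q_m(x_i)|\le L_m^{-P/5},\tag{9}$$
provided $P$ is large. At the two extreme degrees we make particular choices.

- Since $Sh\perp U_{m_0}$, we may take $q_{m_0}=0$.
- In Lemma 11 we have $\tau=O((\log n)^d)=o(M)$. That lemma and Markov's polynomial inequality put $h$ within $L_M^{-P}$ of $\Pi_M$ in $C^1(\mathbb B)$. In particular $\|\nabla h\|\le CM^2$. Together with (6), this lets us choose $q_M$ with $\|W-q_M\|\le L_M^{-P/5}$ on all of $\mathbb B$.

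**Telescoping.** By (9) and Lemma 7, $\|q_{2m}-q_m\|\le e^{Cm}L_m^{-P/5}$. Summing over the dyadic degrees gives, for large $P$,
$$\|W\|\le n^{-P/5}\Big(e^{-PM/5}+\sum_{m\ge1}e^{(C-P/5)m}\Big)\le n^{-P/5}.$$
On the other hand, integrate $\nabla(h/F)=W/F^2$ from the origin, where $h$ vanishes. By (5), this gives $1=\|h\|\le n^C\|W\|$. For $P>5C$ the two bounds contradict each other.

So there are fewer than $k=O(m_0^d)$ support points. This proves (a) and (b). ∎

### 5.7 Proof of (c)

We use trigonometric moment matrices, an idea from [25]. Let $G^*=N(0,I_d)$. Saha and Guntuboyina [24, §2] show that the NPMLE has squared Hellinger error $O_{\mathbb P}((\log n)^{C}/n)$ for subgaussian mixing distributions. So with probability $1-o(1)$, every NPMLE $\hat G$ satisfies $\|\varphi*\hat G-\varphi*G^*\|_{L^1}\le n^{-1/3}$.

Let $m=\lfloor\log n/(20d)\rfloor$, and define
$$M_G=\Big(\int e^{\mathrm i(j-l)\cdot\theta/\sqrt m}\,dG(\theta)\Big)_{j,l\in\{1,\dots,m\}^d}.$$
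Its rank is at most the size of the support of $G$.

Restricting the Gaussian integral to $[-\pi\sqrt m,\pi\sqrt m]^d$ and using Parseval's identity gives $M_{G^*}\succeq e^{-\pi^2dm/2}I$.

Taking Fourier transforms shows that each entry of $M_{\hat G}-M_{G^*}$ has modulus at most $e^{dm/2}n^{-1/3}$. The operator norm of this difference is thus at most $m^de^{dm/2}n^{-1/3}$, which is less than $e^{-\pi^2dm/2}$ for large $n$. Hence $M_{\hat G}$ has full rank $m^d$. ∎

## 6. Scope

Theorems 1–3 need noise in the labels and a smooth, strictly convex loss. They do not cover noiseless interpolation. The two bounds in Theorem 2(c) differ by a factor $\log^3n$. Theorem 4(a) is sharp up to a constant in each fixed dimension, and the dependence of that constant on $d$ has not been optimized.
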